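# The Ax–Katz theorem with the true dimension, and optimal divisibility of Frobenius eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb A^n$ be defined over $\mathbb F_q$ by $r$ equations of degrees at most $d_1\ge\dots\ge d_r$. We prove that the Ax–Katz theorem remains true when the expected dimension $n-r$ is replaced by $\dim X$. We obtain $q$-divisibility bounds for the Frobenius eigenvalues on each compactly supported $\ell$-adic cohomology group of an affine variety, and on each primitive cohomology group of a projective variety. They improve the bounds of Esnault–Wan and the later bounds of Wan–Zhang. For affine varieties of codimension at least two and all $d_i\ge2$, they are optimal in every degree.

## 1. Introduction

Let $\mathbb F=\overline{\mathbb F}_p$ and let $\ell\ne p$ be a prime. For a variety $S$ over $\mathbb F_q\subset \mathbb F$, write $H^i_c(S)=H^i_c(S_{\mathbb F},\mathbb Q_\ell)$. A Frobenius module has *colevel* $\ge\mu$ if all eigenvalues of the geometric Frobenius are divisible by $q^\mu$ as algebraic integers. This condition is insensitive to finite extensions of $\mathbb F_q$, and it passes to subquotients and extensions. For $d_1\ge\dots\ge d_s\ge1$ put
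$$\mu_j(N;d_1,\dots,d_s)=j+\max\Big(0,\Big\lceil\frac{N-j-(d_1+\dots+d_s)}{d_1}\Big\rceil\Big).$$

Fix $d_1\ge\dots\ge d_r\ge 1$. Let $X\subsetneq V$ be the nonempty zero set of polynomials $f_1,\dots,f_r$ over $\mathbb F_q$, some of which may be zero. We consider two cases.

* **Affine case.** $V=\mathbb A^n$ and $\deg f_i\le d_i$. Put $N=n$ and $\mathsf H^i(X)=H^i_c(X)$.
* **Projective case.** $V=\mathbb P^n$ and $f_i$ is a form of degree $d_i$. Put $N=n+1$ and $\mathsf H^i(X)=\operatorname{coker}(H^i(\mathbb P^n)\to H^i(X))$.

Write $m=\dim X$ and $c=n-m$, so that $1\le c\le r$.

### Previous results

The Ax–Katz theorem [Ax, Ka] says that $q^{\mu_0(n;d_1,\dots,d_r)}$ divides $\#X(\mathbb F_q)$ in the affine case. Esnault and Katz [EK] showed that every $\mathsf H^i(X)$ has colevel $\ge\mu_0(N;d_1,\dots,d_r)$. Esnault and Wan improved this beyond the middle degree.

**Theorem EW** ([EW, Theorem 1.3]). *In the projective case, $\mathsf H^{m+j}(X)$ and $H_c^{m+j+1}(\mathbb P^n\setminus X)$ have colevel $\ge\mu_j(n+1;d_1,\dots,d_r)$ for $0\le j\le m+1$.*

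They asked for the affine analogue. It was proved by Wan and Zhang [WZ2], and independently by Rai and Shuddhodan (see the introduction of [WZ2]).

The best previous bounds known to me are the stronger ones of Wan and Zhang, proved in [WZ1] for rigid cohomology and in [WZ2, §2] for $\ell$-adic cohomology. Put $t_s=\#\{i>s: d_i=d_1\}$. In both cases their bounds are
$$\mu_j(N-t_c;\,d_1,\dots,d_c)\ \text{ for }\mathsf H^{m+j}(X),\qquad \mu_0(N-t_{c+j};\,d_1,\dots,d_{c+j})\ \text{ for }\mathsf H^{m-j}(X).\tag{WZ}$$
In the lowest degree $n-r$, this is still the Ax–Katz bound.

### New results

**Theorem A.** *In both the affine and the projective case:*

*(a) For $0\le j\le m+1$, the groups $\mathsf H^{m+j}(X)$ and $H_c^{m+j+1}(V\setminus X)$ have colevel at least*
$$\mu_j(N;\,d_1,\dots,d_c).$$

*(b) For $1\le j\le r-c$, the groups $\mathsf H^{m-j}(X)$ and $H_c^{m-j+1}(V\setminus X)$ have colevel at least*
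$$\mu_0(N+j;\,d_1,\dots,d_{c+j}).$$
*They vanish for $j>r-c$.*

The vanishing is well known. Part (a) says that only the $c=\operatorname{codim}X$ largest degrees are needed in Theorem EW. It removes the loss $t_c$ from (WZ), which is present whenever $d_{c+1}=d_1$. Part (b) replaces $N-t_{c+j}$ by $N+j$. This gain persists in the lowest degree, so the Ax–Katz theorem itself improves.

**Theorem B.** *In the affine case, $\#X(\mathbb F_q)$ is divisible by $q^\kappa$, where*
$$\kappa=\max\Big(0,\Big\lceil\frac{\dim X-\sum_{i=1}^r(d_i-1)}{d_1}\Big\rceil\Big).$$

The Ax–Katz theorem is the same statement with $n-r$ in place of $\dim X$.

**Theorem C.** *Fix $n$, degrees $d_1\ge\dots\ge d_r\ge2$, and $c$ with $2\le c\le\min(n,r)$. Let $\max(0,n-r)\le i\le 2(n-c)$, and let $\beta$ be the affine bound of Theorem A in degree $i$. Over every $\mathbb F_q$ there is an $X\subset\mathbb A^n$ of codimension $c$, defined by $r$ polynomials of degrees at most $d_1,\dots,d_r$, such that $q^\beta$ is a Frobenius eigenvalue on $H^i_c(X)$.*

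**Equal degrees.** If all $d_i$ equal $d$, Theorem A raises the numerator in (WZ) by $r-c$ in every degree, so the gain is unbounded. The bound no longer depends on $r$. If $X\subset \mathbb A^n$ is cut out by any number of equations of degree $\le d$, then $H^i_c(X)$ has colevel at least
$$\Big\lceil\frac{\dim X-(n-i)(d-1)}{d}\Big\rceil .$$

**Example.** The Segre variety $\mathbb P^1\times\mathbb P^2\subset\mathbb P^5$ is cut out by three quadrics. Its primitive cohomology has the eigenvalue $q$ in degree 2 and $q^2$ in degree 4. The bounds (WZ) are $0$ and $1$. Theorem A gives the exact values $1$ and $2$.

The Hodge-theoretic analogue of Theorem A is not treated here.

### Method

The new ingredient is Proposition 2.5. It is an estimate for a divided-power version of Dwork's operator [Dw, Ka]. As in Katz's proof, a failure of divisibility produces a nonzero polynomial of small degree. We show that this polynomial vanishes to order $r-c$ along a component of $X$, which its degree does not allow. For this we combine a reduction of an ideal with Frobenius powers. That idea is borrowed from the characteristic $p$ proof of the Briançon–Skoda theorem by Hochster and Huneke [HH].

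The passage from point counts to individual cohomology groups uses the method of [Es, EK, EW], together with a triangular change of equations as in [WZ1, WZ2].

## 2. A $p$-adic estimate

In this section $d\ge d_1\ge\dots\ge d_r\ge1$ are integers, and $\bar f_1,\dots,\bar f_r\in\mathbb F[x_1,\dots,x_n]$ satisfy $\deg\bar f_i\le d_i$. Their zero set $X$ has dimension $m=n-c$, with $c\ge1$. We put
$$\kappa=\Big\lceil\frac{m-\sum_i(d_i-1)}{d}\Big\rceil,\qquad \delta=\sum_i d_i-n,$$
and we assume $\kappa\ge1$. Since $m-\sum(d_i-1)=r-c-\delta$, we have
$$\delta+(\kappa-1)d<r-c.\tag{1}$$

### Choice of equations

Let $\mathfrak p$ be the prime ideal of an $m$-dimensional component of $X$. Then $\mathcal O=\mathbb F[x]_{\mathfrak p}$ is a regular local ring of dimension $c$. Put $I=(\bar f_1,\dots,\bar f_r)\mathcal O$ and $\mathfrak q=(\bar f_1,\dots,\bar f_c)\mathcal O$.

**Lemma 2.1.** *After replacing each $\bar f_i$ with $i\le c$ by $\bar f_i+\sum_{l>c}a_{il}\bar f_l$, for suitable $a_{il}\in\mathbb F$, there is an $h\ge0$ with*
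$$I^{h+1}=\mathfrak q I^h.\tag{2}$$

*Proof.* This is the usual construction of a reduction [NR]. We may assume $r>c$. Let $K$ be the residue field of $\mathcal O$. The ideal $I$ is primary to the maximal ideal, so $\bigoplus_t I^t/\mathfrak pI^t$ has dimension $c$. It is a graded quotient of $K[T_1,\dots,T_r]$, and so defines a subscheme of $\mathbb P_K^{r-1}$ of dimension $c-1$.

The linear space $\{T_i+\sum_{l>c}a_{il}T_l=0\text{ for all } i\le c\}$ misses this subscheme for $(a_{il})$ in a nonempty open subset of $\mathbb A_K^{c(r-c)}$. That subset has a point with coordinates in the infinite field $\mathbb F$. For this choice, $I^{h+1}=\mathfrak qI^h+\mathfrak pI^{h+1}$ for large $h$. Nakayama's lemma gives (2). ∎

This replacement changes neither $X$ nor the degree bounds. We assume (2) from now on. Then $\bar f_1,\dots,\bar f_c$ is a system of parameters of $\mathcal O$, hence a regular sequence.

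### The operator

Let $W=W(\mathbb F)$ be the ring of Witt vectors, $\sigma$ its Frobenius, and $R=W[x_1,\dots,x_n]$. Choose $\mathbb F_q$ containing the coefficients of the $\bar f_i$. Choose lifts $f_i\in W(\mathbb F_q)[x]$ with $\deg f_i\le d_i$. Form the divided power algebra
$$D=\bigoplus_{k\in\mathbb Z_{\ge0}^r}R\,z^{[k]}\subset R[1/p][z_1,\dots,z_r],\qquad z^{[k]}=\prod_i \frac{z_i^{k_i}}{k_i!}.$$
We write $|k|=\sum k_i$, and we put
$$w_i=f_i+z_i,\qquad \Pi=w_1\cdots w_r .$$

Let $\phi$ be the ring endomorphism of $R[1/p][z]=W[1/p][x,w]$ which is $\sigma$ on $W$ and satisfies $\phi(x_i)=x_i^p$ and $\phi(w_i)=w_i^p$. Then
$$\phi(z_i)=(f_i+z_i)^p-\phi(f_i)\in z_i^p+pR[z]\subset pD.$$
Since $p^t/t!\in p\mathbb Z_p$ for $t\ge1$, we get $\phi(z^{[k]})\in pD$ for $k\ne0$. Also $(z^{[k]})^p\in pD$ for $k\neq 0$. Hence $\phi(D)\subset D$, and
$$\phi(g)\equiv g^p \pmod{pD}\qquad(g\in D).\tag{3}$$

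Write $\mathbf 1=(1,\dots,1)$. Let $C:R\to R$ be the $\sigma^{-1}$-linear map which sends $x^{pu+(p-1)\mathbf 1}$ to $x^u$ and kills all other monomials. It satisfies
$$C(\phi(a)b)=a\,C(b),\qquad \deg C(b)+n\le(\deg b+n)/p.$$

Give $x_i$ degree 1 and $z_i$ degree $d_i$, and set $\deg 0=-\infty$. Then $\deg w_i\le d_i$ and $\deg\phi(g)\le p\deg g$. Define
$$\mathcal M=\{\xi\in\operatorname{Hom}_R(D,R):\ \deg\xi(g)\le\deg g+\delta\ \text{ for all }g\in D\}.$$
It suffices to check the degree condition on the basis $z^{[k]}$. If all values of $\xi\in\mathcal M$ lie in $p^eR$, then $\xi\in p^e\mathcal M$.

For $\xi\in\mathcal M$ put
$$(\Psi\xi)(g)=C\big(\xi(\Pi^{p-1}\phi(g))\big).$$
This is $R$-linear in $g$. Moreover $\deg\xi(\Pi^{p-1}\phi(g))+n\le p(\deg g+\delta+n)$, so $\Psi\xi\in\mathcal M$. Thus $\Psi$ is an additive endomorphism of $\mathcal M$. With $Q=p^\nu$, induction on $\nu$ gives
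$$(\Psi^\nu\xi)(g)=C^\nu\big(\xi(\Pi^{Q-1}\phi^\nu(g))\big).\tag{4}$$

The next lemma is an explicit form of the familiar relation between the Nygaard and Hodge filtrations.

**Lemma 2.2.** *For each $k$ there is $b_k\in D$ with $b_k\equiv z^{[k]}\pmod{pD}$ and $\phi(b_k)\in p^{|k|}D$.*

*Proof.* Fix $z=z_i$. Put $\theta_0=z$ and $\theta_{e+1}=\theta_e^p/p$. Let $t=\sum t_ep^e$ be a base $p$ expansion. By Legendre's formula, $z^t/t!$ equals $\prod_e\theta_e^{t_e}$ up to a unit of $\mathbb Z_p$. So it suffices to find $\gamma_e\in \theta_e+pD$ with $\phi(\gamma_e)\in p^{p^e}D$, and then to take products.

Take $\gamma_0=z$. Given $\gamma_e$, write $\phi(\gamma_e)=p^{p^e}u$ with $u\in D$, and put
$$\gamma_{e+1}=\gamma_e^p/p-p^{\,p^{e+1}-1}u.$$
Since $\gamma_e^p\equiv\theta_e^p \pmod{p^2D}$, we have $\gamma_{e+1}\in\theta_{e+1}+pD$. By (3),
$$\phi(\gamma_{e+1})=p^{\,p^{e+1}-1}(u^p-\phi(u))\in p^{\,p^{e+1}}D.\qquad ∎$$

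### Local cohomology along the chosen component

Let $R'$ be the localization of $R$ at the preimage of $\mathfrak p$. It is a regular local ring of dimension $c+1$, with $R'/p=\mathcal O$. Put $\Delta=f_1\cdots f_c$ and $\Delta_i=\Delta/f_i$ for $i\le c$. Consider
$$\mathcal H=R'[1/\Delta]\Big/\sum_{i=1}^cR'[1/\Delta_i]\;=\;\varinjlim_t R'/(f_1^t,\dots,f_c^t).$$
The sequence $f_1^t,\dots,f_c^t,p$ is a system of parameters of $R'$, hence regular. So $\mathcal H$ has no $p$-torsion.

Similarly $\mathcal H/p\mathcal H=\varinjlim\mathcal O/(\bar f_1^t,\dots,\bar f_c^t)$. The transition maps here are injective, because $\bar f_1,\dots,\bar f_c$ is a regular sequence. In particular, for $B\in\mathcal O$,
$$[B/\Delta]=0\text{ in }\mathcal H/p\mathcal H\quad\Longrightarrow\quad B\in\mathfrak q.\tag{5}$$

Fix $M\ge1$ and put $R_M=R'/p^M$. The $z_i$ are nilpotent modulo $p^MD$. So modulo $p^M$, the element $w_i$ becomes invertible as soon as $f_i$ is inverted. Each $\xi\in\mathcal M$ extends by scalars to a map
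$$D\otimes_RR_M[1/\Delta]\to R_M[1/\Delta].$$
For $g\in D$ and $a\in\mathbb Z_{\ge1}^c$ we can therefore define
$$\langle\xi;g,a\rangle_M=\big[\xi(g\,w_1^{-a_1}\cdots w_c^{-a_c})\big]\in\mathcal H/p^M\mathcal H .$$
These classes are additive in $\xi$ and compatible with lowering $M$.

**Lemma 2.3.** *Suppose $p^\nu\ge r+rp(h+1)M$. Then $\langle\Psi^\nu\xi;g,a\rangle_M=0$ for all $\xi\in\mathcal M$, all $g\in D$, and all $a\in\mathbb Z_{\ge1}^c$ with $|a|<r$.*

*Proof.* Put $Q=p^\nu$. In $D'=D\otimes_RR'$ consider the ideals
$$\mathcal I=(w_1,\dots,w_r),\qquad\mathcal J=(w_1,\dots,w_c),\qquad\mathfrak n=(p,z_1,\dots,z_r).$$
The quotient map $R'[z]\to R'[z]/(p,z)=\mathcal O$ sends $w_i$ to $\bar f_i$. So (2) gives $\mathcal I^{h+1}\subset\mathcal J\mathcal I^h+\mathfrak n$. It follows that
$$\mathcal I^{\,t+L(h+1)}\subset\mathcal J^t+\mathfrak n^L\qquad(t,L\ge0).$$
Indeed, this is trivial if $t=0$ or $L=0$. Otherwise the left side lies in $\mathcal J\,\mathcal I^{\,t-1+L(h+1)}+\mathfrak n\,\mathcal I^{\,t+(L-1)(h+1)}$, and we use induction on $t+L$.

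Take $t=Q(r-1)$ and $L=rpM$. Since $z_i^p\in pD$, we have $\mathfrak n^L\subset p^MD'$. The hypothesis says that $r(Q-1)\ge t+L(h+1)$. Since $\Pi^{Q-1}\in\mathcal I^{r(Q-1)}$ and $|a|\le r-1$, we obtain
$$\Pi^{Q-1}\in\mathcal J^{Q|a|}+p^MD'\subset(w_1^{Qa_1},\dots,w_c^{Qa_c})+p^MD'.\tag{6}$$

Next we localize (4). Let $\Sigma\subset R$ be any multiplicative set. For $s\in R$ we have $\phi(s)\equiv s^p \pmod p$. So modulo $p^M$, inverting $\Sigma$ is the same as inverting $\phi(\Sigma)$. Hence $\phi$ extends to $\Sigma^{-1}(D/p^M)$, and $C$ extends to $\Sigma^{-1}(R/p^M)$ by $C(b/\phi(s))=C(b)/s$. These extensions are compatible with enlarging $\Sigma$. Formula (4) remains valid for $g\in\Sigma^{-1}(D/p^M)$, because both sides are $R$-linear in $g$.

Thus, in $R_M[1/\Delta]$,
$$(\Psi^\nu\xi)\Big(g\prod_{i\le c}w_i^{-a_i}\Big)=C^\nu\,\xi\Big(\phi^\nu(g)\,\Pi^{Q-1}\prod_{i\le c}w_i^{-Qa_i}\Big).$$
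By (6), the argument of $\xi$ on the right is a sum of $c$ terms, of which the $i$-th comes from $D\otimes_R R_M[1/\Delta_i]$. The map $C^\nu\xi$ sends that term into the image of $R_M[1/\Delta_i]$. So the class in $\mathcal H/p^M\mathcal H$ is zero. ∎

**Lemma 2.4.** *Let $\xi\in\mathcal M$. Suppose that*

1. *$\xi(z^{[k]})\in pR$ whenever $|k|\ge\kappa$, and*
2. *$\langle\xi;g,a\rangle_1=0$ for all $g\in D$ and all $a\in\mathbb Z^c_{\ge1}$ with $|a|<r$.*

*Then $\xi\in p\mathcal M$.*

*Proof.* Suppose not. Choose $k$, with $|k|$ maximal, such that the reduction $A\in\mathbb F[x]$ of $\xi(z^{[k]})$ is nonzero. Then $|k|\le\kappa-1$, so (1) gives
$$\deg A\le\delta+(\kappa-1)d<r-c.\tag{7}$$

Modulo $p$, the element $z^{[k]}\prod_{i\le c}w_i^{-a_i}$ equals $z^{[k]}\prod_{i\le c}\bar f_i^{-a_i}$ plus a combination of the $z^{[k']}$ with $|k'|>|k|$. Write $\bar f^a=\prod_{i\le c}\bar f_i^{a_i}$. By the maximality of $|k|$, the second hypothesis gives
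$$[A/\bar f^{a}]=0\ \text{ in }\mathcal H/p\mathcal H\qquad(a\in\mathbb Z^c_{\ge1},\ |a|<r).$$

We claim that $A\in\mathfrak q^{r-c}$. Suppose $A\in\mathfrak q^l$ with $0\le l<r-c$. Write $A=\sum_{|b|=l}A_b\bar f^b$, with $b\in\mathbb Z^c_{\ge0}$ and $A_b\in\mathcal O$. Fix $b$ and take $a=b+\mathbf 1$, so that $|a|=l+c<r$. Every other index $b'$ has $b'_i\ge a_i$ for some $i$, so its term contributes zero to $[A/\bar f^a]$. Hence $[A_b/\Delta]=0$, and $A_b\in\mathfrak q$ by (5). Thus $A\in\mathfrak q^{l+1}$, and the claim follows.

In particular $A\in\mathfrak p^{r-c}\mathcal O$. Let $e=\deg A$. Some Hasse derivative of $A$ of order $e$ is a nonzero constant. A differential operator of order $e$ maps $\mathfrak p^{e+1}\mathcal O$ into $\mathfrak p\mathcal O$. Therefore $A\notin\mathfrak p^{e+1}\mathcal O$, and so $e\ge r-c$. This contradicts (7). ∎

**Proposition 2.5.** *There is $\nu_0$ such that $\Psi^\nu\mathcal M\subset p^{\kappa(\nu-\nu_0)}\mathcal M$ for all $\nu\ge\nu_0$.*

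*Proof.* Choose $\nu_0\ge0$ such that $p^\nu\ge r+rp(h+1)\kappa\nu$ for all $\nu\ge\nu_0$. We use induction on $\nu$. The case $\nu=\nu_0$ is trivial.

Let $\nu>\nu_0$ and $\eta\in\mathcal M$. Write $\Psi^{\nu-1}\eta=p^{e_0}\eta'$, where $e_0=\kappa(\nu-1-\nu_0)$ and $\eta'\in\mathcal M$. It suffices to show the following: if $\Psi^\nu\eta=p^e\xi$ with $\xi\in\mathcal M$ and $0\le e<e_0+\kappa$, then $\xi\in p\mathcal M$. We check the two hypotheses of Lemma 2.4.

First, Lemma 2.2 gives
$$p^e\xi(b_k)=p^{e_0}\,C\big(\eta'(\Pi^{p-1}\phi(b_k))\big)\in p^{e_0+|k|}R.$$
So for $|k|\ge\kappa$ we have $\xi(z^{[k]})\equiv\xi(b_k)\equiv0\pmod p$.

Second, $e+1\le\kappa\nu$, so Lemma 2.3 applies with $M=e+1$. For $|a|<r$ it gives $p^e\langle\xi;g,a\rangle_{e+1}=0$ in $\mathcal H/p^{e+1}\mathcal H$. Since $\mathcal H$ has no $p$-torsion, $\langle\xi;g,a\rangle_1=0$. ∎

## 3. Counting points

Call a locally closed subset $S$ of $\mathbb A^n_{\mathbb F}$ or $\mathbb P^n_{\mathbb F}$ *$\kappa$-divisible* if it is defined over some $\mathbb F_q$ such that $Q^\kappa$ divides $\#S(\mathbb F_Q)$ for every power $Q$ of $q$. In this section we prove Theorem B in this weaker sense. The field extension is removed at the end of §4.

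**Lemma 3.1.** *Let $\alpha_1,\dots,\alpha_s$ be distinct nonzero algebraic numbers, and let $m_1,\dots,m_s$ be nonzero integers. If the numbers $y_t=\sum_i m_i\alpha_i^t$, $t\ge1$, have bounded denominators, then every $\alpha_i$ is an algebraic integer.*

*Proof.* Inverting a Vandermonde matrix expresses $\alpha_i^t$ as a linear combination of $y_t,\dots,y_{t+s-1}$, with algebraic coefficients independent of $t$. So the powers of $\alpha_i$ have bounded denominators, and $\alpha_i$ is integral. ∎

Below, $[z^t]G$ denotes the coefficient of $z^t$ in $G$.

**Lemma 3.2.** *Let $y\in W(\mathbb F_Q)$ and $\rho(z)=(y+z)^Q-y$. The series*
$$\sum_{t\ge0}\,[z^t]\big((y+z)^{Q-1}\rho(z)^t\big)$$
*converges in $W$. Its sum is $(1-Q)^{-1}$ if $y$ is a unit, and $0$ otherwise.*

*Proof.* Work in $(W/p^M)((z))$, for arbitrary $M$. Since $\rho\equiv z^Q \pmod p$, the powers of $\rho/z$ tend to zero $z$-adically. So almost all terms of the series vanish modulo $p^M$, and their sum is
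$$[z^{-1}]\ \frac{(y+z)^{Q-1}}{z-\rho(z)}.$$

Let $\tau$ be the Teichmüller representative of $y \bmod p$, and put $z_0=\tau-y\in pW$. Then $\rho(z_0)=z_0$. Thus $z-\rho(z)=(z-z_0)U(z)$, where $U\equiv1-z^{Q-1}\pmod p$ is a unit of $W[[z]]$. Expanding $1/(z-z_0)=\sum_{l\ge0}z_0^lz^{-l-1}$, we find that the coefficient is
$$\frac{(y+z_0)^{Q-1}}{U(z_0)}=\frac{\tau^{Q-1}}{1-\rho'(z_0)}=\frac{\tau^{Q-1}}{1-Q\tau^{Q-1}}.$$
Finally, $\tau^{Q-1}$ is $1$ if $y$ is a unit and $0$ otherwise. ∎

**Proposition 3.3.** *Let $n,r\ge0$ and $d\ge1$. Let $X\subset\mathbb A^n_{\mathbb F}$ be the nonempty zero set of $r$ polynomials $\bar f_i$ of degrees at most $d_i$, where $d\ge d_1\ge\dots\ge d_r\ge1$. Then $X$ is $\kappa$-divisible for*
$$\kappa=\max\Big(0,\Big\lceil\frac{\dim X-\sum_i(d_i-1)}{d}\Big\rceil\Big).$$

*Proof.* Fix $d$ and use induction on $n+r$. The assertion is clear if $\kappa=0$ or $X=\mathbb A^n$, which covers the cases $n=0$ and $r=0$. Otherwise we are in the situation of §2.

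After a translation, we may assume that the origin lies on a component of dimension $m=\dim X$. Choose the equations as in Lemma 2.1. Let $Q=p^\nu$ be a power of $q$ with $\nu\ge\nu_0$, and let $T=\{\tau\in W:\tau^Q=\tau\}$.

*Step 1: an indicator function.* Let $G_k\in R$ be the coefficient of $z^{[k]}$ in $\Pi^{Q-1}\phi^\nu(z^{[k]})$. Since $\phi^\nu(z_i)=(f_i+z_i)^Q-f_i(x^Q)$, we have
$$G_k=\prod_{i=1}^r\,[z_i^{k_i}]\Big((f_i+z_i)^{Q-1}\big((f_i+z_i)^Q-f_i(x^Q)\big)^{k_i}\Big).$$
Let $\chi:T^n\to\{0,1\}$ be the indicator function of the set where all the $f_i$ take unit values. Lemma 3.2 gives
$$\chi(\tau)=(1-Q)^r\sum_kG_k(\tau)\qquad(\tau\in T^n).\tag{8}$$

*Step 2: divisibility of coefficients.* We claim that
$$[x^{(Q-1)u}]\,G_k\in p^{\kappa(\nu-\nu_0)}W\qquad\text{for all }k\text{ and all }u\in\mathbb Z_{\ge1}^n.\tag{9}$$
The element $\Pi^{Q-1}\phi^\nu(z^{[k]})$ has degree at most $(Q-1)\sum d_i+Q\sum k_id_i$. Hence $\deg G_k\le(Q-1)\sum(k_i+1)d_i$, and we may assume $|u|\le\sum(k_i+1)d_i$.

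This inequality says that $\deg x^{u-\mathbf 1}\le\deg z^{[k]}+\delta$. So there is $\xi\in\mathcal M$ with $\xi(z^{[k]})=x^{u-\mathbf 1}$ which kills the other basis elements. By (4),
$$(\Psi^\nu\xi)(z^{[k]})=C^\nu(x^{u-\mathbf 1}G_k).$$
The coefficient of $x^{u-\mathbf 1}$ on the right is $\sigma^{-\nu}([x^{(Q-1)u}]G_k)$. So (9) follows from Proposition 2.5.

*Step 3: inclusion–exclusion.* For $E\subset\{1,\dots,n\}$, let $T^E\subset T^n$ and $\mathbb A^E\subset\mathbb A^n$ be the subsets where the coordinates outside $E$ vanish. For a function $G:T^n\to W$ put
$$\Lambda(G)=\sum_E(-Q)^{n-|E|}\sum_{\tau\in T^E}G(\tau).$$
On a monomial, $\Lambda(x^e)=\prod_i\big(\sum_{\tau\in T}\tau^{e_i}-Q\cdot0^{e_i}\big)$, with $0^0=1$. This equals $(Q-1)^n$ if every $e_i$ is a positive multiple of $Q-1$, and $0$ otherwise. By (8) and (9), the integer $\Lambda(\chi)$ is divisible by $p^{\kappa(\nu-\nu_0)}$.

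For $J\subset\{1,\dots,r\}$, let $X_{E,J}\subset\mathbb A^E$ be the zero set of the $\bar f_i$ with $i\in J$. Then
$$\Lambda(\chi)=\sum_{E,J}(-1)^{|J|}(-Q)^{n-|E|}\,\#X_{E,J}(\mathbb F_Q).\tag{10}$$
The term with $|E|=n$ and $|J|=r$ is $\pm\#X(\mathbb F_Q)$.

The induction hypothesis applies to every other $X_{E,J}$. By the choice of origin, $X_{E,J}$ is nonempty and has dimension at least $m-(n-|E|)$. Moreover,
$$n-|E|+\Big\lceil\frac{m-(n-|E|)-\sum_{i\in J}(d_i-1)}{d}\Big\rceil\ge\kappa.$$
So, after enlarging $\mathbb F_q$, every other term of (10) is divisible by $Q^\kappa$.

It follows that the numbers $\#X(\mathbb F_{q^t})/q^{\kappa t}$, $t\ge1$, have bounded denominators. By the rationality of the zeta function [Dw], they have the form $\sum m_i\alpha_i^t$ of Lemma 3.1. So they are algebraic integers, and hence integers. ∎

## 4. Proof of Theorems A and B

We use Grothendieck's trace formula and the following three facts.

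**(F1)** Frobenius eigenvalues on $H^i_c$ of any variety are algebraic integers [De, Corollaire 5.5.3].

**(F2)** *Let $S\subset\mathbb P^n$ be locally closed of dimension $\le e$, and let $A$ be a general hyperplane. For $i>e$ there is a Frobenius-equivariant surjection $H_c^{i-2}(S\cap A)(-1)\to H^i_c(S)$.*

Indeed, Deligne's theorem [Es, Theorem 2.1] says that for any $\ell$-adic sheaf $\mathcal F$ on $\mathbb P^n$ and general $A$, the Gysin map $H^{i-2}(A,\mathcal F|_A)(-1)\to H^i_A(\mathbb P^n,\mathcal F)$ is an isomorphism. Take $\mathcal F$ to be the extension by zero of $\mathbb Q_{\ell,S}$. Artin vanishing on the affine variety $\overline S\setminus A$ gives $H^i(\mathbb P^n\setminus A,\mathcal F)=0$ for $i>e$, and (F2) follows. This is the argument of [EW]; compare the Gysin lemma of [WZ2].

**(F3)** *If $S$ is the zero set of $t$ functions on a smooth affine variety of pure dimension $n$, then $H^i_c(S)=0$ for $i<n-t$.*

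For $t=0$ this is Artin vanishing together with Poincaré duality. In general, let $S'$ be the zero set of the first $t-1$ functions. Both $S'$ and $S'\setminus S$ are zero sets of $t-1$ functions on smooth affine varieties. Now use induction and the exact sequence $H^i_c(S')\to H^i_c(S)\to H^{i+1}_c(S'\setminus S)$.

**Lemma 4.1.** *Let $0\le e\le n$. Let $S$ be the zero set of $n-e$ functions on an affine open subset of $\mathbb P^n_{\mathbb F}$, and suppose $\dim S\le e$. Let $\lambda_0\le\lambda_1\le\cdots$ be integers with $\lambda_j\ge j$. Suppose that, for successively general hyperplanes $A_1,\dots,A_e$, the section $S^{(j)}=S\cap A_1\cap\dots\cap A_j$ is $(\lambda_j-j)$-divisible for $0\le j\le e$. Then $H_c^{e+j}(S)$ has colevel $\ge\lambda_j$ for all $j\ge0$.*

*Proof.* Work over a sufficiently large $\mathbb F_q$. We have $\dim S^{(j)}\le e-j$. By descending induction on $j\le e$, we prove that
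$$H_c^{e-j+l}(S^{(j)})\text{ has colevel }\ge\lambda_{j+l}-j\quad\text{for all }l\ge0 .$$

Let $l\ge1$. If $j=e$, the group is zero. If $j<e$, then by (F2) it is a quotient of $H_c^{e-(j+1)+(l-1)}(S^{(j+1)})(-1)$, and the induction hypothesis gives the bound.

Let $l=0$. The groups $H^i_c(S^{(j)})$ with $i>e-j$ have colevel $\ge\lambda_j-j$, by what we just proved. Those with $i<e-j$ vanish by (F3). Combine the trace formula with the divisibility hypothesis. For all $t\ge1$, the trace of the $t$-th power of Frobenius on $H_c^{e-j}(S^{(j)})$ is then divisible by $q^{t(\lambda_j-j)}$ as an algebraic integer. By (F1) and Lemma 3.1, this group has colevel $\ge\lambda_j-j$.

The case $j=0$ is the lemma. ∎

We now take $X\subset V$ as in Theorem A, and work over $\mathbb F$.

### Step 1: a chain of subvarieties

We construct polynomials $g_1,\dots,g_r$, with $g_s$ of degree $\le d_s$ (a form of degree $d_s$ in the projective case). Put $X_0=V$ and $X_s=\{g_1=\dots=g_s=0\}$. We require
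$$(g_1,\dots,g_s,f_{s+1},\dots,f_r)=(f_1,\dots,f_r),\qquad\dim(X_s\setminus X)\le n-s.$$
A set of negative dimension is understood to be empty.

Given $g_1,\dots,g_{s-1}$, choose a point on each irreducible component of $X_{s-1}\setminus X$. At each of these points, some $f_i$ with $i\ge s$ is nonzero. Let $y=1$ in the affine case. In the projective case let $y$ be a linear form vanishing at none of the points. For general $a_i\in\mathbb F$, the polynomial
$$g_s=f_s+\sum_{i>s}a_i\,y^{d_s-d_i}f_i$$
vanishes at none of the points, and so it has the required properties.

Thus $X_r=X$ and $\dim X_c=m$. Put $S_s=X_{s-1}\setminus X_s$. Then $\dim S_s\le n-s+1$, and $S_s$ is the zero set of $s-1$ functions on the affine open set $\{g_s\ne0\}\subset V$. In the projective case these functions are $g_i^{d_s}/g_s^{d_i}$ for $i<s$. By (F3),
$$H^i_c(S_s)=0\qquad(i<n-s+1).\tag{11}$$

### Step 2: the strata

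For $c\le s\le r$ and $j\ge0$ put
$$\lambda(s,j)=\mu_j(N+s-c;d_1,\dots,d_s)=j+\max\Big(0,\Big\lceil\frac{N-c-j-\sum_{i\le s}(d_i-1)}{d_1}\Big\rceil\Big).$$
Since $1\le d_{s+1}\le d_1$, we have
$$\lambda(s,j+1)\ge\lambda(s,j),\qquad\lambda(s,j)\ge\lambda(s+1,j),\qquad\lambda(s+1,j+1)\ge\lambda(s,j).\tag{12}$$
The bounds in Theorem A are $\lambda(c,j)$ in part (a) and $\lambda(c+j,0)$ in part (b).

Let $L\subset V$ be the intersection of $j$ successively general hyperplanes, and let $s\ge c$. Let $Z_s$ be $X_s\cap L$ in the affine case, and the affine cone over $X_s\cap L$ in the projective case.

We claim that $Z_s$ is $(\lambda(s,j)-j)$-divisible. If $j>m$, then $\lambda(s,j)=j$ and there is nothing to prove. If $j\le m$, then $X_s\cap L$ contains $X\cap L$, which has dimension $m-j$. So $\dim Z_s\ge N-c-j$, and the claim follows from Proposition 3.3 with $d=d_1$.

Let $s>c$. The number $\#(S_s\cap L)(\mathbb F_Q)$ equals $\#Z_{s-1}(\mathbb F_Q)-\#Z_s(\mathbb F_Q)$ in the affine case, and this difference divided by $Q-1$ in the projective case. By (12), $S_s\cap L$ is therefore $(\lambda(s,j)-j)$-divisible. Lemma 4.1, applied whenever $S_s$ is nonempty, gives
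$$H_c^{n-s+1+j}(S_s)\text{ has colevel }\ge\lambda(s,j)\qquad(c<s\le r,\ j\ge0).\tag{13}$$

The strata $S_{c+1},\dots,S_r$ arise from a filtration of $X_c\setminus X$ by closed subsets. So every eigenvalue on $H^i_c(X_c\setminus X)$ occurs on some $H^i_c(S_s)$ with $s>c$. From (11), (12) and (13) we get:

* For $j\ge0$, the group $H_c^{m+j+1}(S_s)$ has colevel $\ge\lambda(s,j+s-c)\ge\lambda(c,j)$.
* For $j\ge1$, the group $H_c^{m-j+1}(S_s)$ vanishes if $s<c+j$. Otherwise it has colevel $\ge\lambda(s,s-c-j)\ge\lambda(c+j,0)$.

Hence $H_c^{i+1}(X_c\setminus X)$ satisfies the bound, or the vanishing, which Theorem A asserts for $\mathsf H^i(X)$.

### Step 3: the affine case

By (F3), $H^i_c(X_c)=0$ for $i<m$. By the claim in Step 2 with $s=c$, and Lemma 4.1, the group $H_c^{m+j}(X_c)$ has colevel $\ge\lambda(c,j)$. The exact sequence
$$H^i_c(X_c)\to H^i_c(X)\to H_c^{i+1}(X_c\setminus X)$$
now proves the assertions about $X$.

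For the complement, use
$$H^i_c(X)\to H_c^{i+1}(\mathbb A^n\setminus X)\to H_c^{i+1}(\mathbb A^n).$$
The last group is nonzero only if $i+1=2n$. In the range of Theorem A, this occurs only in part (a) with $c=1$ and $j=n$. There the eigenvalue is $q^n$ and the asserted bound is $n$.

### Step 4: the projective case

The set $\mathbb P^n\setminus X_c$ is the union of the strata $S_1,\dots,S_c$. By (11), $H_c^{i+1}(\mathbb P^n\setminus X_c)=0$ for $i<m$.

The variety $X_c$ has dimension $m$ and is defined by $c$ forms of degrees $d_1,\dots,d_c$. By Theorem EW applied to $X_c$, the group $H_c^{m+j+1}(\mathbb P^n\setminus X_c)$ has colevel $\ge\lambda(c,j)$ for $0\le j\le m+1$. The exact sequence
$$H_c^{i+1}(\mathbb P^n\setminus X_c)\to H_c^{i+1}(\mathbb P^n\setminus X)\to H_c^{i+1}(X_c\setminus X)$$
proves the assertions about $\mathbb P^n\setminus X$. Those about $X$ follow from the injection $\mathsf H^i(X)\hookrightarrow H_c^{i+1}(\mathbb P^n\setminus X)$. This proves Theorem A. ∎

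**Proof of Theorem B.** By (12), every affine bound in Theorem A is at least $\lambda(r,0)=\kappa$. Colevel is insensitive to finite field extensions. So over the original field $\mathbb F_q$, all Frobenius eigenvalues on $H^*_c(X)$ are divisible by $q^\kappa$. The trace formula gives $q^\kappa\mid\#X(\mathbb F_q)$. ∎

## 5. Proof of Theorem C

Say that a subvariety $Z\subset\mathbb A^t$ has *type* $(s,\mu)$ if $q^\mu$ is a Frobenius eigenvalue on $H_c^{t-s}(Z)$. By the Künneth formula, types add under products. The space $\mathbb A^j$ has type $(-j,j)$, and $\mathbb G_m\subset\mathbb A^1$ has type $(0,0)$. We use three more building blocks.

**(i)** The hypersurface $K_e=\{x_1\cdots x_e=0\}\subset\mathbb A^e$ has type $(1,0)$. Indeed, $H_c^{e-1}(K_e)$ surjects onto $H^e_c(\mathbb G_m^e)$.

**(ii)** Let $d=d_1\ge2$. For every $t\ge1$ there is a hypersurface $Y_t\subset\mathbb A^t$ of degree $\le d$ and type $(1,\lceil t/d\rceil-1)$.

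Take $Y_1=\{x(x-1)=0\}$, and $Y_t=K_t$ for $2\le t\le d$. If $Y_t=\{g=0\}$, put
$$Y_{t+d}=\{g(x)+y_1\cdots y_d=0\}.$$
Its closed subset $Y'=\{y_2\cdots y_d=0\}$ equals $Y_t\times\mathbb A^1\times K_{d-1}$, which has type $(1,\lceil t/d\rceil)$. The complement of $Y'$ is isomorphic to $\mathbb A^t\times\mathbb G_m^{d-1}$. Consider the exact sequence
$$H_c^{t+d-1}(Y_{t+d})\to H_c^{t+d-1}(Y')\to H_c^{t+d}(\mathbb A^t\times\mathbb G_m^{d-1}).$$
If $t\ge2$, the last group is zero. If $t=1$, it has dimension one, while the eigenvalue $q$ has multiplicity at least two on the middle group. In both cases $Y_{t+d}$ has the required type.

**(iii)** Let $e_c,\dots,e_{c+j}\ge2$. Take a variable $x_0$ and disjoint blocks of $e_l-1$ further variables, for $c\le l\le c+j$. Let $M_l$ be the product of the variables in block $l$. Put
$$B=\{x_0M_c=\dots=x_0M_{c+j}=0\}.$$
Then $B$ has codimension one and type $(j+1,0)$. Indeed, its open part $\{x_0\ne0\}$ is $\mathbb G_m\times\prod_l K_{e_l-1}$, which has this type. Its closed part $\{x_0=0\}$ is an affine space of positive dimension, on which the eigenvalue $1$ does not occur.

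We now construct $X$. All unused equations are taken to be zero. Put $m=n-c$.

*Degree $m+j$, with $0\le j\le m$.* Since $n-j\ge c$, we can choose $t\ge1$ and $1\le e_l\le d_l$ for $2\le l\le c$ such that $t+\sum e_l=n-j$, and such that either $t=1$ or all $e_l=d_l$. Put
$$X=Y_t\times K_{e_2}\times\dots\times K_{e_c}\times\mathbb A^j .$$
It has codimension $c$ and type $(c-j,\ j+\lceil t/d_1\rceil-1)$. In either alternative, the second entry equals $\mu_j(n;d_1,\dots,d_c)$.

*Degree $m-j$, with $1\le j\le r-c$ and $j<m$.* Choose $t\ge1$, integers $1\le e_l\le d_l$ for $2\le l<c$, and integers $2\le e_l\le d_l$ for $c\le l\le c+j$. We require that $t+\sum e_l=n+j$, and that either $t=1$ or all $e_l=d_l$. This is possible because the least allowed value of $t+\sum e_l$ is $c+2j+1\le n+j$. Put
$$X=Y_t\times K_{e_2}\times\dots\times K_{e_{c-1}}\times B .$$
It lies in $\mathbb A^n$, has codimension $c$, and has type $(c+j,\ \lceil t/d_1\rceil-1)$. In either alternative, the second entry equals $\mu_0(n+j;d_1,\dots,d_{c+j})$.

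*Degree $0$, when $r\ge n$.* The bound is $0$. The $n$ polynomials
$$x_1(x_1-1),\quad x_2,\dots,x_c,\quad x_1x_{c+1},\dots,x_1x_n$$
define the disjoint union of $\mathbb A^m$ and a rational point. So $1$ is an eigenvalue on $H^0_c$. ∎
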